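\documentclass[12pt,reqno,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\title[GROWTH EXPONENTS OF PERIODIC POINTS]{GROWTH EXPONENTS OF PERIODIC POINTS: THE REAL ANALYTIC CASE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\G}{{\mathcal{G}}}
\newcommand{\D}{{\mathcal{D}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{abstract}
We prove that for almost every real analytic diffeomorphism of a compact manifold, in the sense of prevalence, the growth rate of the number of periodic points is at most the topological entropy, with equality on surfaces. The same holds among volume preserving and among symplectic diffeomorphisms.
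\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected real analytic manifold of dimension $d$, without boundary. Given a smooth map $f:M\to M$ we write
\begin{equation}
\Fix f^n=\{x\in M\;|\;f^n(x)=x\},\qquad P_n(f)=\#\Fix f^n,
\end{equation}
and define the periodic exponent of $f$ as
\begin{equation}\label{eq: rho}
\rho(f)=\limsup_{n\to\infty}\frac1n\log^+P_n(f)\in[0,\infty].
\end{equation}

A second exponent is obtained by counting all orbits up to a small error. Fix a distance $|x-y|$ on $M$ and consider the Bowen balls
\[
B_n(x,\epsilon)=\{y\in M\;|\;|f^i(x)-f^i(y)|\leqslant\epsilon\textrm{ for }0\leqslant i<n\}.
\]
If $R_n(\epsilon)$ is the least number of them needed to cover $M$, the topological entropy of $f$ is
\begin{equation}\label{eq: entropy}
h(f)=\sup_{\epsilon>0}\;\limsup_{n\to\infty}\frac1n\log R_n(\epsilon).
\end{equation}
It is always finite. R. Bowen (\cite{Bo1}) showed that $\rho(f)=h(f)$ for Axiom A diffeomorphisms, and asked (\cite{Bo2}) whether this equality is generic. A theorem of A. Katok (\cite{Kat}) gives one half of it on surfaces:
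\begin{equation}\label{eq: katok}
\rho(f)\geqslant h(f)\quad\textrm{for every $C^2$ diffeomorphism $f$, if }d=2.
\end{equation}

Upper bounds have a longer history. M. Artin and B. Mazur (\cite{AM}) proved in 1965 that the number of isolated periodic points grows at most exponentially for a dense set of smooth maps. In 2000 V. Kaloshin (\cite{Kal}) found open sets of $C^r$ diffeomorphisms, $2\leqslant r<\infty$, in which arbitrarily fast growth is Baire generic. Analyticity does not remove this phenomenon: by M. Asaoka (\cite{As}), fast growth is dense in an open set of real analytic Hamiltonian diffeomorphisms of a surface.

V. I. Arnold (\cite{Ar}) posed the problem of proving that $\rho(f)<\infty$ almost always, in a measure theoretic sense. If this is taken to mean almost every member of a Baire generic family, it is false in finite smoothness, as P. Berger (\cite{Be}) has shown. The other standard reading, adopted by Kaloshin and B. Hunt, is prevalence (\cite{Ch}, \cite{HSY}). For a group $\G$ of diffeomorphisms of $M$ it may be formulated as follows. A property holds for \emph{almost every} element of $\G$ if there is a compactly supported probability measure $\nu$ on $\G$ such that
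\begin{equation}\label{eq: prevalence}
\textrm{for every $f\in\G$, the map $g\circ f$ has the property for $\nu$-a.e. }g.
\end{equation}
The properties we consider are invariant under conjugation, so it does not matter on which side $g$ is placed. Using additive perturbations in a Euclidean domain to define prevalence, Kaloshin and Hunt obtained

\begin{thm}[\cite{KH1}, \cite{KH2}]\label{thm: KH}
Let $r>1$. For a prevalent $C^r$ diffeomorphism $f$ and every $\delta>0$ there is $C>0$ such that $P_n(f)\leqslant\exp(Cn^{1+\delta})$ for all $n$.
\end{thm}

The general case is announced in \cite{KH1}, and \cite{KH2} carries out the proof in dimension one. We know of no better published bound for prevalent analytic maps. In another direction, D. Burguet (\cite{Bu2}) proved that for $C^\infty$ surface diffeomorphisms the entropy does control those saddles whose Lyapunov exponents are bounded away from zero.

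In this paper we solve the prevalence form of Arnold's problem in the analytic category, with the exponent predicted by Bowen.

\begin{thm}\label{thm: main}
Let $\G$ be the group of all real analytic diffeomorphisms of $M$, or the subgroup preserving an analytic volume form (here $d\geqslant2$), or the subgroup preserving an analytic symplectic form. Then almost every $f\in\G$ satisfies
\begin{equation}
\rho(f)\leqslant h(f).
\end{equation}
\end{thm}

Both theorems rest on a lower bound for
\begin{equation}\label{eq: gamma}
\gamma_n(f)=\min\Big\{1,\;\inf_{x\in\Fix f^n}|\det(I-Df^n(x))|\Big\},
\end{equation}
but they use it differently. Theorem \ref{thm: KH} is deduced from the fact that nondegenerate fixed points of $f^n$ cannot be too close together. This bounds $P_n$ by a power of $e^n/\gamma_n$, a quantity in which the entropy plays no part. We will show instead that \emph{every} analytic map satisfies
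\begin{equation}\label{eq: introcount}
P_n(f)\leqslant A\,e^{(h(f)+\eta)n}\Big(1+\log\frac1{\gamma_n(f)}\Big)^A
\end{equation}
for each $\eta>0$ and some $A=A(f,\eta)$. Thus $\rho(f)$ can exceed $h(f)$ only if $\gamma_n(f)$ is doubly exponentially small infinitely often. The Borel--Cantelli Lemma will exclude this, even in the conservative setting where elliptic points persist.

On surfaces we are able to compute $\rho(f)$ exactly and to locate the periodic points. Let $\mu_n$ be the uniform probability measure on $\Fix f^n$. In \S4 we will prove

\begin{thm}\label{thm: surface}
Let $d=2$ and let $\G$ be as in Theorem \ref{thm: main}. Then almost every $f\in\G$ satisfies
\begin{equation}
\rho(f)=h(f)
\end{equation}
and has the following property. If $h(f)>0$, there is $p\in\N$ such that $\frac1n\log P_n(f)\to h(f)$ along the multiples $n$ of $p$, and every limit of $\mu_n$ along these $n$ is a measure of maximal entropy.
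\end{thm}

Our results are in fact more general than Theorem \ref{thm: main}: a single measure $\nu$ works for all Gevrey classes at once (these are defined in \S2). We prove \eqref{eq: introcount} in \S2, and construct $\nu$ and estimate $\gamma_n$ in \S3. Finite dimensional families are treated in \S4. In \S5 we discuss the limits of the method.

\section{Counting nondegenerate orbits}

By \cite{Mo} we may assume that $M$ is an analytic submanifold of the cube $(-\frac12,\frac12)^N\subset\R^N$, and we use the Euclidean distance. Choose $r_0\in(0,1]$ such that the nearest point projection $\pi$ onto $M$ is analytic near the closure of the $r_0$-neighborhood $U$ of $M$. A map $F:M\to M$ will be identified with $F\circ\pi:U\to M$. This creates no new periodic points. At a point of $\Fix F^n$ it only adds zero eigenvalues to $DF^n$, so $\det(I-DF^n)$ is unchanged.

We say that $F$ is of \emph{Gevrey class} $s\geqslant1$ if for some $C_F\geqslant2$
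\begin{equation}\label{eq: gevrey}
\|D^kF\|\leqslant C_F^k\,(k!)^s\quad\textrm{on }U,\qquad\forall k\geqslant1.
\end{equation}
Class $1$ consists of the analytic maps. The first lemma is the classical method of majorants.

\begin{lem}\label{lem: iterates}
Each Gevrey class is closed under composition. If $F$ satisfies \eqref{eq: gevrey} and $L\geqslant2C_F$, then
\[
\|D^kF^p\|\leqslant L^{pk}(k!)^s\quad\textrm{on }U,\qquad\forall k,p\geqslant1.
\]
\end{lem}

\begin{proof}
Associate with a map $G$ the formal series
\[
a_G(t)=\sum_{k\geqslant1}(k!)^{-s}\sup\|D^kG\|\;t^k .
\]
Fa\`a di Bruno's formula gives
\[
\frac{\|D^k(F\circ G)\|}{k!}\leqslant\sum_{l=1}^k\;\sum_{\substack{k_1+\dots+k_l=k\\ k_i\geqslant1}}\frac{\sup\|D^lF\|}{l!}\prod_{i=1}^l\frac{\sup\|D^{k_i}G\|}{k_i!}.
\]
Since $l!\,k_1!\cdots k_l!\leqslant k!$, the series $a_{F\circ G}$ is majorized coefficientwise by $a_F\circ a_G$. Now \eqref{eq: gevrey} says that $a_F$ is majorized by $C_Ft/(1-C_Ft)$, whose $p$-th iterate is $C_F^pt/(1-(C_F+\dots+C_F^p)t)$. Both assertions follow.
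\end{proof}

For the rest of this section we fix $F$ satisfying \eqref{eq: gevrey}, and $L\geqslant 2C_F$ such that $F$ is $L$-Lipschitz on $M$.

Call a map defined on $(0,1)^N$ \emph{$r$-normalized} if it is $C^r$ and all partial derivatives of its components, of orders $1,\dots,r$, are bounded by $1$. We recall the algebraic lemma of Y. Yomdin and M. Gromov (\cite{Y2}, \cite{Gr}; complete proofs are in \cite{Bu1} and \cite{BN}).

\begin{lem}\label{lem: algebraic}
Let $Z\subset[-2,2]^{2N}$ be a semialgebraic set of dimension at most $N$. Then $Z$ is the union of the images of at most $C$ $r$-normalized maps $(0,1)^N\to Z$, where $C$ depends only on $N$, $r$, and the number and degrees of the polynomials defining $Z$.
\end{lem}

The next lemma is also due to Yomdin (\cite{Y2}, \cite{Gr}). We include the derivation because we need the dependence on $\epsilon$.

\begin{lem}\label{lem: yomdin}
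For every $\eta>0$ there are $\epsilon_0,C>0$ with the following property. For all $x\in M$, $n\in\N$ and $0<\epsilon\leqslant1$, the ball $B_n(x,\epsilon_0)$ is a union of at most $Ce^{\eta n}\epsilon^{-N}$ sets $W$ satisfying
\begin{equation}\label{eq: small}
\operatorname{diam}F^i(W)\leqslant\epsilon,\qquad0\leqslant i<n.
\end{equation}
\end{lem}

\begin{proof}
Take $r,q\in\N$. Below $C_r$ denotes constants depending only on $r$ and $N$. Put $Q=[-1,1]^N$ and
\[
G_i(u)=\epsilon_0^{-1}\big(F^q(F^{iq}(x)+\epsilon_0u)-F^{(i+1)q}(x)\big),\qquad G^{(i)}=G_{i-1}\circ\dots\circ G_0.
\]
If $\epsilon_0$ is small in terms of $r$ and $q$, each $G_i$ is defined on $3Q$ and its derivatives of orders $1,\dots,r$ are bounded by $L^q$.

We claim that the set
\[
Q_i=\{u\;|\;G^{(l)}(u)\in Q\textrm{ for }0\leqslant l\leqslant i\}
\]
is covered by the images of at most $(C_rL^{qN/r})^{i+1}$ maps $\phi$ such that $G^{(l)}\circ\phi$ is $r$-normalized with values in $3Q$ for all $l\leqslant i$. For $i=0$ translations will do.

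Let $\phi$ be one of the maps at stage $i$. The derivatives of $G^{(i+1)}\circ\phi$ of orders $1,\dots,r$ are at most $C_rL^q$. Cover $(0,1)^N$ by $C_rL^{qN/r}$ open subcubes of side $(C_rL^q)^{-1/r}$, and let $\Lambda$ be the affine parametrization of one of them. By Taylor's formula
\[
G^{(i+1)}\circ\phi\circ\Lambda=T+E,
\]
where $T$ is a polynomial of degree less than $r$, and $E$ is $r$-normalized with values in $Q$. The left side can lie in $Q$ only where $T\in2Q$. Lemma \ref{lem: algebraic} parametrizes $\{(t,T(t))\;|\;t\in(0,1)^N,\ T(t)\in2Q\}$ by $C_r$ maps $(\psi,T\circ\psi)$. For $l\leqslant i+1$ the maps $G^{(l)}\circ\phi\circ\Lambda\circ\psi$ take values in $3Q$ and have derivatives of orders $1,\dots,r$ bounded by $C_r$. One more subdivision into $C_r$ cubes normalizes them all, and the claim is proved.

For $i=\lfloor(n-1)/q\rfloor$ we have $B_n(x,\epsilon_0)\subset x+\epsilon_0Q_i$. Cut the domain of each $\phi$ into cubes of side $cL^{-q}\epsilon$, with $c=c(N)$ small. The corresponding subsets of $B_n(x,\epsilon_0)$ satisfy \eqref{eq: small}. It remains to choose first $r$ and then $q$ so large that $C_r^{1/q}L^{N/r}\leqslant e^\eta$.
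\end{proof}

We now count periodic points. As in \cite{AM} we pass to polynomial equations and apply B\'ezout's theorem, and as in \cite{Bu2} we work inside one Bowen ball. The point is to cut the orbit into a \emph{bounded} number of long pieces and approximate each piece separately. The number of unknowns then stays bounded, and the degree needed is only logarithmic in the precision.

\begin{prop}\label{prop: count}
For every $\eta>0$ there are $\epsilon_0,A>0$, depending only on $M$, $s$, $C_F$ and $\eta$, such that for all $x\in M$, $n\in\N$ and $0<\gamma\leqslant1$ the number of points $z\in B_n(x,\epsilon_0)$ with
\begin{equation}\label{eq: nondeg}
F^n(z)=z,\qquad|\det(I-DF^n(z))|\geqslant\gamma
\end{equation}
is at most $Ae^{\eta n}(1+\log\frac1\gamma)^A$.
\end{prop}

\begin{proof}
Fix $k_0\in\N$ with $L^{N/k_0}\leqslant e^{\eta/3}$ and let $k=\min\{k_0,n\}$. Set
\[
t_i=\lfloor in/k\rfloor,\qquad p_i=t_i-t_{i-1},\qquad p=\max_ip_i\leqslant n/k_0+1.
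\]
Give $(\R^N)^k$ the maximum of the norms of the factors, and define on $U^k$
\[
\Theta(y_0,\dots,y_{k-1})=\big(F^{p_i}(y_{i-1})-y_i\big)_{1\leqslant i\leqslant k},\qquad y_k=y_0 .
\]
A point $z$ satisfying \eqref{eq: nondeg} gives a zero $\mathbf z=(F^{t_i}(z))_{0\leqslant i<k}$ of $\Theta$.

The linear system $D\Theta(\mathbf z)u=w$ reads $A_iu_{i-1}-u_i=w_i$, where $A_k\cdots A_1=DF^n(z)$. It implies
\[
(DF^n(z)-I)u_0=\sum_{i=1}^kA_k\cdots A_{i+1}w_i ,
\]
and $\|(DF^n(z)-I)^{-1}\|\leqslant(1+L^n)^{N-1}/\gamma$. The other $u_i$ are found recursively from $u_0$. Hence for a large constant $C_1$ the number $K=e^{C_1n}/\gamma$ satisfies
\begin{equation}\label{eq: K}
\|D\Theta(\mathbf z)^{-1}\|\leqslant K,\qquad\|D^2\Theta\|\leqslant K,\qquad L^n\leqslant K.
\end{equation}
Put
\[
r=\lceil6\log_2K\rceil,\qquad\epsilon=\tfrac14r_0L^{-p}(r+1)^{-s}.
\]
Increasing $C_1$, we may assume that $K>4$ and $K^{-3}\leqslant\epsilon$.

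Let $W\subset M$ be a nonempty set satisfying \eqref{eq: small}, and pick $c\in W$. Let $\tilde\Theta$ be obtained from $\Theta$ by replacing each $F^{p_i}$ with its Taylor polynomial of degree $r$ at $F^{t_{i-1}}(c)$. By Lemma \ref{lem: iterates} and $(r+1)!\leqslant(r+1)^r$, on the ball of radius $2\epsilon$ about that point both the error and its derivative are at most
\[
L^{p(r+1)}\big((r+1)!\big)^s(2\epsilon)^r\leqslant L^p2^{-r}\leqslant K^{-5}.
\]

Suppose $z\in W$ satisfies \eqref{eq: nondeg}. The last estimate applies on the closed ball of radius $K^{-3}$ about $\mathbf z$. On this ball the map
\[
y\mapsto y-D\Theta(\mathbf z)^{-1}\tilde\Theta(y)
\]
has derivative of norm at most $K(K\cdot K^{-3}+K^{-5})\leqslant\frac12$, by \eqref{eq: K}, and it moves $\mathbf z$ by at most $K^{-4}$. So it has a fixed point $\tilde{\mathbf z}$ with $|\tilde{\mathbf z}-\mathbf z|\leqslant2K^{-4}$. This is a zero of $\tilde\Theta$ at which $D\tilde\Theta$ is invertible.

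The same argument with $\Theta$ in place of $\tilde\Theta$ shows that $\mathbf z$ is the only zero of $\Theta$ in the ball. As $4K^{-4}<K^{-3}$, different points $z$ give different points $\tilde{\mathbf z}$. But $\tilde\Theta=0$ is a system of $Nk$ equations of degree at most $r$ in $Nk$ unknowns, and by B\'ezout's theorem it has at most $r^{Nk}$ nondegenerate solutions. Therefore $W$ contains at most $r^{Nk_0}$ points satisfying \eqref{eq: nondeg}.

Take $\epsilon_0$ from Lemma \ref{lem: yomdin} applied with $\eta/3$. The number to be estimated is at most
\[
Ce^{\eta n/3}\epsilon^{-N}r^{Nk_0}\leqslant C'e^{2\eta n/3}(r+1)^{N(s+k_0)} .
\]
Since $r+1\leqslant C''n(1+\log\frac1\gamma)$, the proposition follows.
\end{proof}

Summing over a cover of $M$ by $R_n(\epsilon_0)$ Bowen balls, we get \eqref{eq: introcount} for every Gevrey map. This suggests calling $F$ \emph{Diophantine} if
\begin{equation}\label{eq: diophantine}
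\lim_{n\to\infty}\frac1n\log\Big(1+\log\frac1{\gamma_n(F)}\Big)=0,
\end{equation}
and we have proved

\begin{cor}\label{cor: criterion}
If $F$ is Diophantine and belongs to some Gevrey class, then $\rho(F)\leqslant h(F)$.
\end{cor}

\section{Perturbations and measure estimates}

In this section we construct $\nu$ and show that $g\circ f$ is almost surely Diophantine. Quantitative forms of the Kupka--Smale theorem go back to Yomdin (\cite{Y1}). From Kaloshin and Hunt (\cite{KH1}, \cite{KH2}) we take two ideas: to perturb by interpolation polynomials along an orbit, and to reduce an orbit with close returns to a shorter almost periodic one. Their lower bound for the hyperbolicity is much stronger than the bound for $\gamma_n$ below. We need less, and this allows a short proof on $M$ itself, in any dimension and in the presence of an invariant form.

We treat the three groups of Theorem \ref{thm: main} together. Let $\omega$ be zero, the volume form or the symplectic form. Accordingly let $H$ be $\GL_d(\R)$, $\SL_d(\R)$ or the symplectic group, with Lie algebra $\mathfrak h$. Fix finitely many smooth charts $U_l$ in which $\omega$ is standard, and compact sets $K_l\subset U_l$ covering $M$. Choose $r_1\in(0,\frac12]$ such that $U_l$ contains the closed $3r_1$-neighborhood of $K_l$ in $M$. In these charts an $\omega$-preserving diffeomorphism has derivative in $H$, and the 1-jets of $\omega$-preserving vector fields at a point form the space $\R^d\times\mathfrak h$.

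To a smooth map $u$ from $\R^N$ to a suitable $\R^e$ we attach an $\omega$-preserving vector field $\D u$ on $M$:
\begin{enumerate}
\item if $\omega=0$, then $e=N$ and $\D u$ is the orthogonal projection of $u$ to $TM$;
\item if $\omega$ is a volume form, then $u$ is a $(d-2)$-form on $\R^N$ and $\iota_{\D u}\omega=du|_M$;
\item if $\omega$ is symplectic, then $e=1$ and $\iota_{\D u}\omega=du|_M$.
\end{enumerate}
In each case $\D$ is a linear differential operator of order at most one with analytic coefficients. For polynomial $u$ we denote by $\|u\|_1$ the sum of the absolute values of its coefficients.

\begin{lem}\label{lem: interpolation}
There is $C>0$ with the following property. Let $0<\sigma\leqslant\frac12$, and let $z_0,\dots,z_{m-1}\in M$ satisfy $|z_i-z_0|\geqslant\sigma$ for $i\neq0$. Let $X$ be an $\omega$-preserving vector field near $z_0$ whose 1-jet at $z_0$ has norm at most $1$. Then there is a polynomial $u$ with $\|u\|_1\leqslant\sigma^{-Cm}$ such that $\D u$ has the same 1-jet as $X$ at $z_0$, and zero 1-jet at $z_1,\dots,z_{m-1}$.
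\end{lem}

\begin{proof}
Near $z_0$ we can write $X=\D u_0$ with $u_0$ smooth; in cases (2) and (3) this is the Poincar\'e lemma. Replacing $u_0$ with its Taylor polynomial of degree two does not change the 1-jet of $\D u_0$ at $z_0$. So polynomials of degree at most two map onto the bundle of 1-jets of $\omega$-preserving fields, and by compactness of $M$ we may take $\|u_0\|_1$ bounded by a constant. Put
\[
w(x)=\prod_{i=1}^{m-1}\left(\frac{\langle x-z_i,z_0-z_i\rangle}{|z_0-z_i|^2}\right)^3,\qquad u=\big(1-(1-w)^3\big)u_0 .
\]
Then $u$ has the same 2-jet as $u_0$ at $z_0$, and zero 2-jet at the other points. The bound follows because $\|\cdot\|_1$ is submultiplicative.
\end{proof}

Let $X_1,X_2,\dots$ be the fields $\D u$, where $u$ runs through all monomials multiplied by standard basis vectors of $\R^e$. Since $M\subset(-\frac12,\frac12)^N$, the fields $X_\beta\circ\pi$ extend holomorphically to one neighborhood of $M$ in $\C^N$, on which $\sum_\beta\sup|X_\beta|<\infty$. Let $\xi_{j,\beta}$ $(j,\beta\in\N)$ be independent and uniformly distributed in $[-1,1]$. For a small $\kappa>0$ set
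\begin{equation}\label{eq: nu}
Y_j=\kappa2^{-j}\sum_\beta\xi_{j,\beta}X_\beta,\qquad g=\lim_{j\to\infty}\exp Y_j\circ\dots\circ\exp Y_1 ,
\end{equation}
where $\exp Y$ is the time one map of $Y$.

The map $\exp Y_j$ moves points by $O(\kappa2^{-j})$, so the compositions converge uniformly on a smaller complex neighborhood of $M$. By Cauchy's estimates, $g$ and every finite or infinite product of consecutive factors in \eqref{eq: nu} are $O(\kappa)$-close to the identity in $C^4$. They are therefore analytic diffeomorphisms preserving $\omega$. We define $\nu$ to be the law of $g$. It is carried by a continuous image of a Hilbert cube, and its support is as close to the identity as we please.

The reason for using infinitely many factors is that, at any given precision, one of them is so small that its effect is almost linear. The effect on multipliers will be measured by the following lemma.

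\begin{lem}\label{lem: sublevel}
There are a cube $V\subset\R^{\dim H}$ centered at $0$, a diffeomorphism $\theta$ of $V$ onto a neighborhood of $I=\theta(0)$ in $H$, and $C,\alpha>0$ such that for all $A\in H$, $|\zeta|=1$ and $\delta>0$
\[
\vol\{t\in V\;|\;|\det(\zeta I-\theta(t)A)|\leqslant\delta\}\leqslant C\big((1+\|A^{-1}\|)^d\,\delta\big)^\alpha .
\]
\end{lem}

\begin{proof}
For $\GL_d(\R)$ take $\theta(t)=I+t$. In the other cases $\mathfrak h$ has a basis $E_i$ of nilpotent matrices, and we take $\theta(t)=\prod_i\exp(t_iE_i)$. Thus $\theta$ is polynomial, and it is a diffeomorphism on a neighborhood of a small closed cube $V$.

A polynomial on $d\times d$ matrices that vanishes on $\theta(V)$ vanishes on $H$. By equivalence of norms in finite dimension, every complex polynomial $P$ of degree at most $d$ satisfies
\[
|P(a)|\leqslant C(1+\|a\|)^d\sup_V|P\circ\theta|,\qquad\forall a\in H.
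\]
Fix $A_*\in H$ with no eigenvalue on the unit circle. Taking $P(a)=\det(\zeta I-aA)$ and $a=A_*A^{-1}$, we obtain $\sup_V|P\circ\theta|\geqslant c(1+\|A^{-1}\|)^{-d}$.

The Remez inequality of \cite{BG} states that a nonzero real polynomial $R$ of degree at most $k$ satisfies
\[
\vol\{t\in V\;|\;|R(t)|\leqslant\tau\sup\nolimits_V|R|\}\leqslant C(V)\,\tau^{1/k}.
\]
It remains to apply this to $R=|P\circ\theta|^2$.
\end{proof}

Now fix a $C^\infty$ diffeomorphism $f$ preserving $\omega$, and put $F=g\circ f$. In the rest of this section $C$ and $L$ denote large constants, which may increase from line to line. They depend on $f$ and $\nu$, but not on the $\xi_{j,\beta}$.

Let $m\in\N$, $|\zeta|=1$ and $0<\sigma,\delta\leqslant r_1$. We call $x\in K_l$ \emph{$(m,\zeta,\sigma,\delta)$-singular} if
\begin{equation}\label{eq: separated}
|F^i(x)-F^{i'}(x)|\geqslant\sigma,\qquad1\leqslant i<i'\leqslant m,
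\end{equation}
and
\begin{equation}\label{eq: resonant}
|F^m(x)-x|\leqslant\delta,\qquad|\det(\zeta I-DF^m(x))|\leqslant\delta,
\end{equation}
the derivative being computed in the chart $U_l$.

\begin{lem}\label{lem: onepoint}
A given point $x\in K_l$ is $(m,\zeta,\sigma,\delta)$-singular with probability at most $\sigma^{-Cm}\delta^{d+\alpha}$.
\end{lem}

\begin{proof}
Let $C_2$ be a large constant, and choose $j$ such that $\lambda=\kappa2^{-j}$ lies in $(\frac12\sigma^{C_2m},\sigma^{C_2m}]$. We condition on all the fields in \eqref{eq: nu} except $Y_j$. Then $F=F_{Y_j}$, where
\[
F_Y=g_+\circ\exp Y\circ g_-\circ f
\]
and $g_\pm$ are fixed. For $i\leqslant m$ we have $|F^i(x)-F_0^i(x)|\leqslant\lambda L^m\leqslant\sigma/4$. So we may assume that the points $F_0(x),\dots,F_0^m(x)$ are $\sigma/2$-separated and that $w=F_0^m(x)$ is within $2r_1$ of $x$. Otherwise the conditional probability is zero.

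Put $\Psi_Y=F_Y^m\circ F_0^{-m}$ and $A_0=DF_0^m(x)\in H$, so that
\begin{equation}\label{eq: factor}
F_Y^m(x)=\Psi_Y(w),\qquad DF_Y^m(x)=D\Psi_Y(w)A_0 .
\end{equation}
Let $b=d+\dim H$, write $\xi_\beta=\xi_{j,\beta}$, and consider
\[
\Phi(\xi)=\big(\Psi_{Y_j}(w),\;\theta^{-1}(D\Psi_{Y_j}(w))\big)\in\R^b .
\]
If $Z=\sum\xi_\beta X_\beta$, then by the chain rule the map $(t,t',y)\mapsto\Psi_{tZ+t'X_\beta}(y)$ has derivatives of order at most three bounded by $L^m$ for $|t|,|t'|\leqslant1$. Hence, for $C_2$ large, $\Phi$ is defined for all $\xi$, and
\begin{equation}\label{eq: almostlinear}
\Big|\frac{\partial\Phi}{\partial\xi_\beta}(\xi)-\lambda T_\beta\Big|\leqslant\lambda^2L^m .
\end{equation}
Here $T_\beta\in\R^d\times\mathfrak h\cong\R^b$ is the 1-jet at $w$ of the vector field
\begin{equation}\label{eq: variation}
\sum_{i=0}^{m-1}(F_0^i\circ g_+)_*X_\beta .
\end{equation}

The $i$-th term of \eqref{eq: variation} contributes through the 1-jet of $X_\beta$ at the point $z_i=g_+^{-1}(F_0^{m-i}(x))$. These points are $\sigma/L$-separated. By Lemma \ref{lem: interpolation} we can make the terms with $i\geqslant1$ vanish and prescribe the term with $i=0$. Thus every standard basis vector of $\R^b$ is a finite combination $\sum c_\beta T_\beta$ with $\sum|c_\beta|\leqslant\sigma^{-Cm}$, where $C$ does not depend on $C_2$.

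Among the finitely many indices used in these combinations, choose a set $J$ of $b$ indices for which the matrix $T_J=(T_\beta)_{\beta\in J}$ has the largest determinant in absolute value. By Cramer's rule the entries of $T_J^{-1}T_\beta$ lie in $[-1,1]$ for every index $\beta$ used. Therefore, in the maximum norm,
\[
\|T_J^{-1}\|\leqslant S,\qquad\textrm{where }S=b\,\sigma^{-Cm}.
\]
We take $C_2$ so large that $b\lambda L^m\leqslant1/(2S)$, and condition further on $\xi_\beta$ for $\beta\notin J$. By \eqref{eq: almostlinear}
\[
|\Phi(\xi)-\Phi(\xi')|\geqslant\frac\lambda{2S}|\xi-\xi'|,\qquad\xi,\xi'\in[-1,1]^J .
\]
So $\Phi$ is injective on this cube with Jacobian at least $(\lambda/2S)^b$, and its conditional law has density at most $(S/\lambda)^b$.

Finally, $\|A_0^{-1}\|\leqslant L^m$. By \eqref{eq: factor} and Lemma \ref{lem: sublevel}, condition \eqref{eq: resonant} confines $\Phi$ to a set of volume at most $L^m\delta^{d+\alpha}$. Since $\sigma\leqslant\frac12$, the product of the two bounds has the required form.
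\end{proof}

\begin{lem}\label{lem: allpoints}
There is $C_3>0$ such that $K_l$ contains an $(m,\zeta,\sigma,\delta)$-singular point with probability at most $\sigma^{-C_3m}\delta^\alpha$.
\end{lem}

\begin{proof}
We may assume $\delta\leqslant\sigma/4$, for otherwise the bound exceeds $1$ when $C_3$ is large. Near a singular point, the left sides in \eqref{eq: separated} and \eqref{eq: resonant} are $L^m$-Lipschitz functions of $x$. Choose a $\delta L^{-m}$-dense subset of $K_l$ with at most $C(L^m/\delta)^d$ elements. If $K_l$ contains a singular point, one of these elements is $(m,\zeta,\sigma/2,2\delta)$-singular. Now apply Lemma \ref{lem: onepoint} to each of them.
\end{proof}

It remains to deal with periodic orbits that violate \eqref{eq: separated}.

\begin{thm}\label{thm: diophantine}
Let $f$ be a $C^\infty$ diffeomorphism of $M$ preserving $\omega$. Then for $\nu$-a.e. $g$ and all sufficiently large $n$
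\[
\gamma_n(g\circ f)\geqslant\exp\big(-n^{3\log_2n}\big).
\]
In particular $g\circ f$ is Diophantine.
\end{thm}

\begin{proof}
Let $B=\max\{1,(C_3+1)/\alpha\}$. For a large $n$ and each divisor $m$ of $n$ put
\[
\sigma_m=\exp\big(-n^{2+2\log_2m}\big),\qquad\delta_m=\sigma_m^{Bn}.
\]
These numbers also depend on $n$. Note that $\sigma_m\leqslant e^{-n^2}$, and
\begin{equation}\label{eq: scales}
\sigma_m\leqslant\sigma_{m'}^{n^2}\quad\textrm{whenever }m'\leqslant m/2 .
\end{equation}
There are at most $n^2$ pairs $(m,\zeta)$ with $m\,|\,n$ and $\zeta^{n/m}=1$. For each pair and each $l$, Lemma \ref{lem: allpoints} shows that $K_l$ contains an $(m,\zeta,\sigma_m,\delta_m)$-singular point with probability at most $\sigma_m^n\leqslant e^{-n^3}$. By the Borel--Cantelli Lemma, almost surely there are no such points once $n$ is large. Fix such $g$ and $n$.

Let $x\in K_l$ be a point of $\Fix F^n$, and write $x_i=F^i(x)$. The function
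\[
\Delta(k)=\max_i|x_{i+k}-x_i|
\]
is subadditive on $\Z/n\Z$, and $\Delta(k)\leqslant L^n|x_{i+k}-x_i|$ for every $i$. Let $m$ be the least divisor of $n$ with
\begin{equation}\label{eq: least}
|x_m-x_0|\leqslant\delta_m^2 .
\end{equation}
It exists because $n$ itself qualifies.

We first claim that \eqref{eq: separated} holds with $\sigma=\sigma_m$. If not, then $\Delta(k)\leqslant L^n\sigma_m$ for some $0<k<m$. Also $\Delta(m)\leqslant L^n\sigma_m$ by \eqref{eq: least}. The number $m'=\gcd(k,m)$ divides $n$, is at most $m/2$, and is congruent modulo $n$ to $ak+a'm$ with $0\leqslant a,a'<n$. For large $n$, \eqref{eq: scales} then gives
\[
|x_{m'}-x_0|\leqslant2nL^n\sigma_m\leqslant\sigma_{m'}^{n^2-1}\leqslant\delta_{m'}^2 ,
\]
contrary to the choice of $m$.

Put $q=n/m$ and $A=DF^m(x)$, in the chart $U_l$. Since $x$ is not singular,
\begin{equation}\label{eq: roots}
|\det(\zeta I-A)|>\delta_m\quad\textrm{whenever }\zeta^q=1 .
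\end{equation}

Next we claim that $x_m=x_0$. All the points $x_{tm}$ lie within $nL^n\delta_m^2$ of $x$, so we may form the differences $v_t=x_{(t+1)m}-x_{tm}$, $t\in\Z/q\Z$, in the chart. As $F^m$ has second derivatives at most $L^m$,
\[
|v_{t+1}-Av_t|\leqslant e^{Cn}\delta_m^2\,|v_t| .
\]
On the other hand, \eqref{eq: roots} shows that the least singular value of $\zeta I-A$ is at least $e^{-Cn}\delta_m$ when $\zeta^q=1$. By Parseval's identity on $\Z/q\Z$,
\[
\sum_t|v_{t+1}-Av_t|^2\geqslant e^{-2Cn}\delta_m^2\sum_t|v_t|^2 .
\]
Since $\delta_m\leqslant e^{-n^2}$, for large $n$ the two inequalities force $v_t=0$ for all $t$.

Consequently $DF^n(x)=A^q$, and by \eqref{eq: roots}
\[
|\det(I-DF^n(x))|=\prod_{\zeta^q=1}|\det(\zeta I-A)|\geqslant\delta_m^n\geqslant\exp\big(-Bn^{4+2\log_2n}\big).
\]
This is at least $\exp(-n^{3\log_2n})$ for large $n$.
\end{proof}

If $f$ is analytic then so is $g\circ f$, and Theorem \ref{thm: main} follows from Theorem \ref{thm: diophantine} and Corollary \ref{cor: criterion}. In view of Lemma \ref{lem: iterates}, the same two results give the more general statement promised in \S1.

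\begin{thm}\label{thm: gevrey}
Let $f$ be an $\omega$-preserving diffeomorphism of $M$ of any Gevrey class. Then for $\nu$-a.e. $g$ the map $g\circ f$ is Diophantine, and
\[
\rho(g\circ f)\leqslant h(g\circ f).
\]
\end{thm}

\section{Several consequences}

Proposition \ref{prop: count} is local, so it also tells us where the periodic points lie. The passage from a local count to equidistribution follows Burguet (\cite{Bu2}).

\begin{thm}\label{thm: limit}
Let $F$ be a Diophantine map of some Gevrey class, and let $\mu_n$ be the uniform probability measure on $\Fix F^n$. If $\mu_{n_j}\to\mu$ weakly along a sequence $n_j\to\infty$, then the entropy of $\mu$ satisfies
\[
h_\mu(F)\geqslant\limsup_{j\to\infty}\frac1{n_j}\log P_{n_j}(F).
\]
\end{thm}

\begin{proof}
Given $\eta>0$, take $\epsilon_0$ from Proposition \ref{prop: count}. Let $\mathcal A$ be a finite partition of $M$ into sets of diameter less than $\epsilon_0$ with $\mu$-null boundaries, and put $\mathcal A^n=\bigvee_{0\leqslant i<n}F^{-i}\mathcal A$. Each atom of $\mathcal A^n$ lies in a ball $B_n(x,\epsilon_0)$. By \eqref{eq: diophantine} it contains at most $e^{2\eta n}$ points of $\Fix F^n$ when $n$ is large.

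The measure $\mu_n$ is invariant, so the normalized Shannon entropy $\frac1kH_{\mu_n}(\mathcal A^k)$ is nonincreasing in $k$. Hence for $k\leqslant n$
\[
\frac1kH_{\mu_n}(\mathcal A^k)\geqslant\frac1nH_{\mu_n}(\mathcal A^n)\geqslant\frac1n\log P_n(F)-2\eta .
\]
Let $n=n_j\to\infty$, then $k\to\infty$, and finally $\eta\to0$.
\end{proof}

On surfaces, known lower bounds match our upper bound.

\begin{proof}[Proof of Theorem \ref{thm: surface}]
By Theorem \ref{thm: diophantine} it suffices to consider a Diophantine $f\in\G$. The equality $\rho(f)=h(f)$ follows from Corollary \ref{cor: criterion} and \eqref{eq: katok}.

Suppose $h(f)>0$. Being $C^\infty$, the map $f$ has a measure of maximal entropy (\cite{Ne}). For a $C^2$ surface diffeomorphism of positive entropy with such a measure, O. Sarig (\cite{Sa}) proved that there is $p\in\N$ with
\[
\liminf_{n\to\infty,\;p|n}e^{-nh(f)}P_n(f)>0 .
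\]
Hence $\frac1n\log P_n(f)\to h(f)$ along the multiples of $p$. By Theorem \ref{thm: limit}, every limit of the corresponding $\mu_n$ has entropy $h(f)$.
\end{proof}

If in addition $f$ is topologically transitive, the measure of maximal entropy is unique by \cite{BCS}, and the measures $\mu_{pn}$ converge to it.

Arnold phrased his problem in terms of families with finitely many parameters. Since $\nu$ does not depend on $f$, we can perturb a whole family at once.

\begin{thm}\label{thm: families}
Let $(f_a)_{a\in[0,1]^k}$ be an analytic family in one of the groups $\G$ of Theorem \ref{thm: main}. Then for $\nu$-a.e. $g$
\[
\rho(g\circ f_a)\leqslant h(g\circ f_a)\quad\textrm{for Lebesgue almost every }a,
\]
with equality if $d=2$.
\end{thm}

\begin{proof}
The functions $\gamma_n$ are lower semicontinuous in the $C^1$ topology. So the pairs $(a,g)$ for which $g\circ f_a$ is Diophantine form a Borel set. By Theorem \ref{thm: diophantine} and Fubini's theorem this set has full measure. Now apply Corollary \ref{cor: criterion} and \eqref{eq: katok}.
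\end{proof}

For example, after composing the standard family
\[
f_a(x,y)=(x+y+a\sin2\pi x,\;y+a\sin2\pi x)
\]
on $\R^2/\Z^2$ with one arbitrarily small analytic area preserving perturbation, we have $\rho=h$ for almost every $a$. Elliptic orbits are included in the count.

\section{Further remarks}

A one dimensional example shows that a power of $\log(1/\gamma)$ is needed in Proposition \ref{prop: count}. On $\R/2\pi\Z$ consider the diffeomorphisms
\[
F_k(x)=x+e^{-k}\sin kx,\qquad k\in\N .
\]
The perturbations are bounded on the strip $|\operatorname{Im}x|\leqslant1$, so \eqref{eq: gevrey} holds with $s=1$ and a constant independent of $k$. Here $P_1(F_k)=2k$ and $\gamma_1(F_k)=ke^{-k}$. Thus $P_1(F_k)$ is asymptotic to $2\log(1/\gamma_1(F_k))$.

Gevrey regularity is essential to our argument at one point. In the proof of Proposition \ref{prop: count} it lets the degree $r$ grow with the precision, while the radius $\epsilon$ shrinks only by a power of $r$. For a general $C^\infty$ map there is no such control, and the bound of Theorem \ref{thm: diophantine} is too weak to compensate. So we do not settle Arnold's problem in the $C^\infty$ category.

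The families in Theorem \ref{thm: families} are typical in the sense of measure, and in particular dense. We make no claim about Baire generic analytic families, which would be the analytic counterpart of the setting of \cite{Be}. Finally, for $d\geqslant3$ we have only the inequality $\rho(f)\leqslant h(f)$. Equality for almost every $f$ would require a substitute for \eqref{eq: katok}.

\begin{thebibliography}{BCS}

\bibitem[Ar]{Ar} V. I. Arnold, \emph{Arnold's problems}, Springer, Berlin, and PHASIS, Moscow, 2004.

\bibitem[AM]{AM} M. Artin and B. Mazur, \emph{On periodic points}, Ann. of Math. \textbf{81} (1965), 82--99.

\bibitem[As]{As} M. Asaoka, \emph{Abundance of fast growth of the number of periodic points in 2-dimensional area-preserving dynamics}, Comm. Math. Phys. \textbf{356} (2017), 1--17.

\bibitem[Be]{Be} P. Berger, \emph{Generic family displaying robustly a fast growth of the number of periodic points}, Acta Math. \textbf{227} (2021), 205--262.

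\bibitem[BN]{BN} G. Binyamini and D. Novikov, \emph{The Yomdin--Gromov algebraic lemma revisited}, Arnold Math. J. \textbf{7} (2021), 419--430.

\bibitem[Bo1]{Bo1} R. Bowen, \emph{Topological entropy and Axiom A}, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970, 23--41.

\bibitem[Bo2]{Bo2} R. Bowen, \emph{On Axiom A diffeomorphisms}, CBMS Regional Conference Series in Mathematics \textbf{35}, Amer. Math. Soc., 1978.

\bibitem[BG]{BG} Yu. Brudnyi and M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. \textbf{7} (1973), 345--356.

\bibitem[Bu1]{Bu1} D. Burguet, \emph{A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math. \textbf{168} (2008), 291--316.

\bibitem[Bu2]{Bu2} D. Burguet, \emph{Periodic expansiveness of smooth surface diffeomorphisms and applications}, J. Eur. Math. Soc. \textbf{22} (2020), 413--454.

\bibitem[BCS]{BCS} J. Buzzi, S. Crovisier and O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. \textbf{195} (2022), 421--508.

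\bibitem[Ch]{Ch} J. P. R. Christensen, \emph{On sets of Haar measure zero in abelian Polish groups}, Israel J. Math. \textbf{13} (1972), 255--260.

\bibitem[Gr]{Gr} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque \textbf{145--146} (1987), 225--240.

\bibitem[HSY]{HSY} B. Hunt, T. Sauer and J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

\bibitem[Kal]{Kal} V. Kaloshin, \emph{Generic diffeomorphisms with superexponential growth of number of periodic orbits}, Comm. Math. Phys. \textbf{211} (2000), 253--271.

\bibitem[KH1]{KH1} V. Kaloshin and B. Hunt, \emph{A stretched exponential bound on the rate of growth of the number of periodic points for prevalent diffeomorphisms I, II}, Electron. Res. Announc. Amer. Math. Soc. \textbf{7} (2001), 17--27 and 28--36.

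\bibitem[KH2]{KH2} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. \textbf{165} (2007), 89--170.

\bibitem[Kat]{Kat} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980), 137--173.

\bibitem[Mo]{Mo} C. B. Morrey, \emph{The analytic embedding of abstract real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 159--201.

\bibitem[Ne]{Ne} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. \textbf{129} (1989), 215--235.

\bibitem[Sa]{Sa} O. Sarig, \emph{Symbolic dynamics for surface diffeomorphisms with positive entropy}, J. Amer. Math. Soc. \textbf{26} (2013), 341--426.

\bibitem[Y1]{Y1} Y. Yomdin, \emph{A quantitative version of the Kupka--Smale theorem}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 449--472.

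\bibitem[Y2]{Y2} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300; addendum, 301--317.

\end{thebibliography}

\end{document}
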